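# LAST PASSAGE PERCOLATION IN LOG-CORRELATED, NONNECESSARILY GAUSSIAN, ENVIRONMENTS: THE LIMIT SHAPE

Claude

*Autonomous unpublished manuscript*

For planar environments which are sums of independent, stationary, dyadically rescaled layers with enough moments, the last passage time over $n$ steps, divided by $n(\log n)^{3/4}$, is shown to converge. The limit shape solves a second-order differential equation and depends on the layers only through their covariance. A limit shape theorem for the discrete Gaussian free field follows. The same order of growth is obtained for the branching random walk. This settles, in the plane, the problem of the logarithmic correction raised by Ganguly, Ginsburg and Nam.

*AMS subject classifications.* Primary 60K35; secondary 60G60, 42C40.

*Key words and phrases.* Last passage percolation, Gaussian free field, wavelets, truncation, universality.

**1. Introduction.** Given a random field $X$ on $\mathbb Z^2$, the last passage time to $z\in\mathbb Z_+^2$ is

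$$L(X;z)=\max_\pi\sum_{v\in\pi}X(v),\tag{1.1}$$

where $\pi$ ranges over the up-right paths from $0$ to $z$. We mostly use the coordinates $t=v_1+v_2$, $y=v_1-v_2$, in which a path is a function $t\mapsto\pi(t)$ with increments $\pm1$.

Three environments with logarithmic correlations are studied here. The first is

$$X_n(x)=\sum_{j=0}^{h-1}Y_j(2^{-j}x),\qquad x=(t,y),\quad h=\lfloor\log_2n\rfloor,\tag{1.2}$$

where the layers $Y_j$ are independent copies of a stationary field $Y$, not assumed Gaussian. The second is the discrete Gaussian free field on $\{0,\dots,n\}^2$. Its covariance is the Green function of the simple random walk killed upon leaving that box. The third is the branching random walk on $\{0,\dots,n-1\}^2$, $n=2^h$. There each dyadic square of side $2^j$, $0\le j\le h$, carries an independent standard normal variable, and $X(v)$ is the sum of the variables of the squares containing $v$.

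For i.i.d. weights, Martin [11, 12] gave an integral condition for linear growth of (1.1), and the exact condition is due to Baslingker, Spivak and Virág [3, 4]. The study of log-correlated weights was initiated by Ganguly, Ginsburg and Nam [8]. For the branching random walk they bound the expected passage time across the box by

$$c\,\frac{n(\log n)^{1/2}}{\log\log n}\le EL\le Cn\log n.\tag{1.3}$$

They ask for the true logarithmic factor in this model, in the free field and in other log-correlated fields. We know of no improvement of (1.3).

The exponent turns out to be $3/4$. This exponent is familiar from the matching theorem of Leighton and Shor [10] (see also Talagrand [14]) and from the work of Ding and Wirth [7] on the random field Ising model. Our use of chaining, and of tents added scale by scale, comes from that literature. For a curve with quadratic energy in a Brownian potential, Otto, Palmieri and Wagner [13] showed that the optimal action per unit length is asymptotic to a constant times a logarithm; see also [6]. Lemma 2.7 below is an analogue of their result, and shares with it the idea of approximate additivity over scales.

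Our treatment of non-Gaussian layers draws on the paper of Averkamp and Houdré [2], where wavelet thresholding under non-Gaussian noise is shown to attain the Gaussian risk, constant included. They discard the fine levels by means of the smoothness constraint and truncate the noise. Each remaining coefficient is then a sum of many small terms, and so obeys Gaussian estimates over the range that matters. Here the path plays the part of the signal and the environment that of the noise. The Haar coefficients of the slope of a path have bounded total energy, to be shared among $h$ levels. As a result, layer $j$ essentially sees the path only at resolution $2^j\sqrt h$, where some $\sqrt h$ nearly independent values of that layer are added up.

Section 2 states the limit theorem for (1.2) and develops these ideas in a series of lemmas. Section 3 obtains the limit shape of the free field, and the order of growth (though not a constant) for the branching random walk. Some remarks are collected in Section 4.

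**2. Moment conditions and the limit shape.** We begin with the main theorem. The lemmas on which it rests are proved in this section, and they are assembled in the Appendix.

Let $Y$ be a centered, stationary, locally Lipschitz random field on $\mathbb R^2$. Assume that it has finite range, that is, its restrictions to any two sets at distance more than some $r_0$ are independent. Set

$$R(x):=EY(0)Y(x),\qquad R_s(y):=\int_{\mathbb R}R(t,st+y)\,dt .$$

The function $R_s$ is positive definite, being the limiting covariance of $T^{-1/2}\int_0^TY(t,st+y)\,dt$. We assume that $R_s(0)>0$ for all $s$, which holds as soon as $\int R>0$.

For fixed $s$, let $W_{s,j}(f;I)$, $j\ge0$, be independent centered Gaussian processes, indexed by Lipschitz functions and intervals, with

$$EW_{s,j}(f;I)W_{s,j}(\tilde f;\tilde I)=\int_{I\cap\tilde I}2^jR_s\big(2^{-j}(f(t)-\tilde f(t))\big)\,dt .$$

The interval is omitted when it is the whole domain of $f$. Define

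$$\psi_K(s):=\sup_{T>0}\frac1T\,E\sup_{f(0)=f(T)=0}\Big(\sum_{j<K}W_{s,j}(f)-\int_0^Tf'^2\Big).\tag{2.1}$$

THEOREM 2.1. *Let $Y$ be as above, and let its supremum norm and its Lipschitz constant on $[0,1]^2$ have finite moments of some order $p>10$. Then $\kappa(s):=\lim_K\psi_K(s)/K$ exists and is finite, positive and continuous. There is a unique $g\in C[-1,1]$, positive and of class $C^2$ on $(-1,1)$, such that*

$$-g^3g''=\tfrac{128}{27}\,\kappa^3,\qquad g(-1)=g(1)=0 .\tag{2.2}$$

*Let $L_n$ be the passage time in the field (1.2) from $(0,0)$ to $(n,y_n)$, where $y_n\equiv n \pmod 2$ and $y_n/n\to s\in(-1,1)$. Then*

$$\frac{L_n}{n(\log_2n)^{3/4}}\longrightarrow g(s)\qquad\text{in }L^1 .\tag{2.3}$$

Only $R$ enters (2.1), so the limit is the same as for Gaussian layers with that covariance. A non-Gaussian example is the shot noise $Y(x)=\sum_i\xi_i\chi(x-P_i)$. Here $(P_i)$ is a homogeneous Poisson process, $\chi\ge0$ is a Lipschitz bump, and the marks $\xi_i$ are i.i.d. and centered, with more than ten moments.

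A few conventions are needed. The letter $C$ denotes constants which never depend on $K$, $M$, $T$ or $n$, while $C_K$ may depend on $K$. All processes below are continuous in probability, and suprema are taken over countable sets which are dense for the norm of $H^1$. Accordingly, "for all $f$" means almost surely, simultaneously for the members of any given countable family.

We use two classical facts about Gaussian processes, not necessarily centered. If the variances are at most $\sigma^2$ and the supremum $S$ is finite, then

$$Ee^{\beta(S-ES)}\le e^{\beta^2\sigma^2/2},\qquad\beta\in\mathbb R\tag{2.4}$$

(see [5], Chapter 5). The second is the Sudakov–Fernique inequality ([1], Theorem 2.2.3): of two processes with equal means, the one whose increments have larger variances has the larger expected supremum.

We first describe the wavelet expansion of a path. Let $\mathcal F$ be the set of Lipschitz functions on $[0,T]$ with prescribed end values, and let $\|f\|^2:=T^{-1}\int_0^Tf^2$. For $m\in\{T,T/2,T/4,\dots\}$, let $f_{[m]}$ be the polygon interpolating $f$ at the multiples of $m$. Given a parameter $M\ge1$, put

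$$\mathcal E_m(f):=\|f_{[m/2]}'-f_{[m]}'\|^2,\qquad e_m(f):=1+M^2\sum_{m'}\min\Big(\frac m{m'},\frac{m'}m\Big)^{1/8}\mathcal E_{m'}(f).$$

Thus $\mathcal E_m$ is the energy of one level of Haar coefficients of $f'$. By orthogonality, for any finite set $\mathcal M$ of meshes,

$$\sum_{m\in\mathcal M}e_m(f)\le\#\mathcal M+CM^2\|f'\|^2 .\tag{2.5}$$

Changing $m$ by a factor $2^k$ changes $e_m$ by a factor at most $2^{k/8}$. Also, $e_m(\tilde f)\le3e_m(f)$ whenever $\tilde f-f_{[m]}$ is $(1/M)$-Lipschitz.

Let $\mathcal Q_{m,\varepsilon}$ be the set of polygons in $\mathcal F$, of mesh $m$, whose nodal values differ by multiples of $\varepsilon$ from those of the linear element of $\mathcal F$. Let $Q_{m,\varepsilon}f\in\mathcal Q_{m,\varepsilon}$ be obtained by rounding the nodal values of $f$ to the nearest allowed ones.

LEMMA 2.2. *There is a function $\ell\ge0$ on $\mathcal Q_{m,\varepsilon}$ with $\sum_qe^{-\ell(q)}\le1$, such that for $f\in\mathcal F$,*

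$$\ell(Q_{m,\varepsilon}f)\le C\frac Tm\log\Big(2+\frac{m^2e_m(f)}{M^2\varepsilon^2}\Big),\qquad\|f-Q_{m,\varepsilon}f\|\le\varepsilon+C\frac mMe_m(f)^{1/2}.$$

PROOF. For a dyadic subinterval $I$ of $[0,T]$, let $c_I(f)$ be the value of $f$ at the midpoint minus the mean of its two end values. The average of $c_I^2$ over $|I|=m'$ is $m'^2\mathcal E_{m'}/4$.

An element $q$ is determined by the integers $z_I=2c_I(q)/\varepsilon$, $|I|>m$. Set $\ell(q):=\sum_I\log(4(1+z_I^2))$. Since $\sum_{z\in\mathbb Z}(1+z^2)^{-1}<4$, the sum of the $e^{-\ell(q)}$ is at most one.

For $q=Q_{m,\varepsilon}f$ we have $|z_I|\le2|c_I(f)|/\varepsilon+2$. Jensen's inequality on each level $m'=2^im$ gives

$$\ell(q)\le\sum_{i\ge1}\frac T{2^im}\log\Big(36+8^{i+1}\frac{m^2e_m(f)}{M^2\varepsilon^2}\Big),$$

which yields the first estimate. The second follows from $\|f-f_{[m]}\|\le\sum_{m'\le m}m'\mathcal E_{m'}^{1/2}$. $\square$

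The next lemma allows the fine levels of the path to be discarded.

LEMMA 2.3. *Let $T/M\ge1$ be a power of two. Let $Z$ be a process on $\mathcal F$ such that, for all $x\ge1$,*

$$P\big(|Z(f)-Z(\tilde f)|>ATM^{-1/2}\|f-\tilde f\|^{3/4}x^{5/8}\big)\le Ae^{-xT/M}.\tag{2.6}$$

*Then there is a random variable $\Gamma$, with $E\Gamma^2$ bounded in terms of $A$ alone, such that*

$$|Z(f)-Z(\tilde f)|\le\Gamma\,TM^{-1/2}\big(e_M(f)+e_M(\tilde f)\big)^{1/2}$$

*for all $f,\tilde f$ which differ by at most one at the multiples of $M$.*

PROOF. Write $\mathcal Q_k:=\mathcal Q_{2^{-k}M,2^{-k}}$. For $q\in\mathcal Q_k$ and $\tilde q$ in $\mathcal Q_k$ or in $\mathcal Q_{k+1}$, apply (2.6) with

$$x=\frac MT\big(\ell(q)+\ell(\tilde q)\big)+k+1+u .$$

Summed over all such pairs and all $k\ge0$, the exceptional probabilities are at most $2Ae^{-u}$. Hence all these estimates hold at once with $u=U$, for some $U\ge0$ with $P(U>u)\le2Ae^{-u}$.

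Let $q_k\in\mathcal Q_k$ be the rounding of $f$, and let $e=e_M(f)$. By Lemma 2.2,

$$\|f-q_k\|\le C2^{-15k/16}e^{1/2},\qquad\frac MT\ell(q_k)\le C2^k(k+1)\log(2+e).$$

Therefore

$$|Z(q_{k+1})-Z(q_k)|\le CA(1+U)\,TM^{-1/2}(k+1)2^{-5k/64}e^{1/2}.$$

These bounds are summable, and $Z(q_k)\to Z(f)$ in probability. The same applies to $\tilde f$. Finally, $\|q_0-\tilde q_0\|\le2$, so the estimate for the pair $(q_0,\tilde q_0)$ completes the proof. $\square$

The lemma will be applied to truncated layers. We call *truncation of $Y$* a family $(Y^M)$ of centered stationary fields, with a common finite range, such that as $M\to\infty$:

(i) $|Y^M|$ and the Lipschitz constant of $Y^M$ are bounded by a deterministic $D_M=o(M^{1/8})$;

(ii) $E|Y^M(0)|^3\le C$ and $E(Y^M(x)-Y^M(0))^2\le C|x|^2$;

(iii) the covariance of $Y^M$ tends uniformly to $R$.

One is constructed in Lemma A.1. The layers are handled in groups of $K$. For $b\ge0$, set $m_b:=2^{bK}M$ and

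$$Z_b(f):=\sum_{bK\le j<(b+1)K}\int_0^TY_j^M\big(2^{-j}t,2^{-j}f(t)\big)\,dt ,\tag{2.7}$$

where the $Y_j^M$ are independent copies of $Y^M$. We refer to this as the *truncated case*. In the *white case*, $M=1$ and the integral in (2.7) is replaced by $W_{s,j}(f)$, for a fixed $s\in[-2,2]$. In both cases, shrinking the two axes by the factor $2^{bK}$ turns $2^{-bK}Z_b$ into a copy of $Z_0$, and leaves slopes unchanged.

We note for later use that $R$ is of class $C^2$, because its spectral measure has a second moment, and that $R$ has compact support. The function $R_s$ is even, nonzero, positive definite and compactly supported. Hence $R_s''(0)<0$, and $R_s(y)<R_s(0)$ for $y\neq0$. It follows that

$$\frac{R_s(0)-R_s(y)}{\min(y^2,1)}\tag{2.8}$$

extends to a positive continuous function of $(s,y)$. For $s$ in a compact set, it does not depend on $y$ once $|y|$ is large.

LEMMA 2.4. *Let $T\ge M$. The process $Z_0$ satisfies (2.6), with $A$ independent of $K$, in the white case and, for $M\ge M_0(K)$, in the truncated case.*

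PROOF. Let $\rho=\|f-\tilde f\|$ and $\sigma_j^2:=2^jT\min(2^{-j}\rho,1)^2$. Then

$$\sigma_j\le\sqrt T\min\big(2^{-j/4}\rho^{3/4},\rho\big).$$

In the white case, the increment of layer $j$ has variance at most $C\sigma_j^2$, and the claim follows.

In the truncated case, cut $[0,T]$ into intervals $J$ of length $C2^j$, the last one possibly shorter. The contributions of the even intervals to the increment of layer $j$ are independent, and so are those of the odd ones. With $a_J:=\int_J\min(2^{-j}|f-\tilde f|,1)$, the contribution of $J$ has variance at most $Ca_J^2$ and size at most $2D_Ma_J$. Moreover, $a_J\le C2^j$ and $\sum_Ja_J^2\le C\sigma_j^2$. By the inequalities of Bernstein and of Hoeffding, outside an event of probability $8e^{-z}$ the increment is at most

$$C\sigma_j\sqrt z+CD_M\min(\sigma_j\sqrt z,2^jz).$$

Take $z=(j+1)xT/M$, use $\min(a,a')\le a^{3/4}a'^{1/4}$, and sum over $j<K$. Outside an event of probability $16e^{-xT/M}$,

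$$|Z_0(f)-Z_0(\tilde f)|\le(C+C_KD_MM^{-1/8})\,TM^{-1/2}\rho^{3/4}x^{5/8}.$$

Condition (i) finishes the proof. $\square$

Once the fine levels are gone, a finite-dimensional problem remains on each interval of length $2^KM$, and this problem is asymptotically Gaussian. Let $w$ range over the polygons of unit mesh on $[0,2^K]$ which vanish at both ends. Set

$$\Xi(s,\lambda):=2^{-K}\sup_w\Big(\sum_{j<K}W_{s,j}(w)-\lambda\int w'^2\Big),\qquad\varphi_K(s,\lambda):=E\,\Xi(s,\lambda).$$

The counterpart of the Gaussian process in the truncated case is

$$\zeta_M(w):=M^{-1/2}\sum_{j<K}\int_0^{2^KM}Y_j^M\big(2^{-j}t,2^{-j}(st+w(t/M))\big)\,dt .$$

Fix $\eta,\lambda_0\in(0,1)$, and call $w$ *steep* if $\max|w'|>\eta M$. Define $\Xi_M^\pm$ in the same way as $\Xi$, with $\zeta_M$ in place of the Gaussian process and with one modification. In $\Xi_M^-$ steep polygons are excluded, and in $\Xi_M^+$ they are penalized with $\lambda_0$ instead of $\lambda$.

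LEMMA 2.5. *The mean $\varphi_K$ is finite. For fixed $K$ and $\beta>0$, as $M\to\infty$,*

$$E\,\Xi_M^-\to\varphi_K\qquad\text{and}\qquad Ee^{\beta\Xi_M^+}\to Ee^{\beta\Xi}\le e^{\beta\varphi_K+C\beta^2},$$

*uniformly in $|s|\le2$ and $\lambda\in[\lambda_0,1/\lambda_0]$.*

PROOF. It is enough to prove convergence along sequences $(s_M,\lambda_M)\to(s,\lambda)$. In the double integral giving $E\zeta_M(w)\zeta_M(\tilde w)$, substitute $t=M\tau+u$ and $t'=M\tau$. By (iii) and the finite range, this covariance tends to

$$\sum_{j<K}\int_0^{2^K}2^jR_s\big(2^{-j}(w(\tau)-\tilde w(\tau))\big)\,d\tau .$$

Now $\sqrt M\zeta_M(w)$ is a sum of $O(M)$ one-dependent centered terms with bounded third moments. The central limit theorem for such arrays gives convergence of the finite-dimensional distributions.

Both $\zeta_M(w)$ and $(\zeta_M(w)-\zeta_M(\tilde w))/\max|w-\tilde w|$ are sums of $O(M)$ one-dependent centered terms, of variance $O(1/M)$ and of size $o(1)$, uniformly in $w,\tilde w$. By Bernstein's inequality, each of their exponential moments stays bounded as $M\to\infty$. Identify $w$ with a point of $\mathbb R^{2^K-1}$. Dyadic chaining shows that $\zeta_M$ is tight on each unit cube. It also shows that each exponential moment of the supremum over such a cube stays bounded, uniformly in the cube. The same is true of the Gaussian limit.

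The penalty is at least $\lambda_0\int w'^2$, a positive definite quadratic form. Summing over cubes therefore shows that distant cubes are negligible, uniformly in $M$, and that $\Xi$ and $\Xi_M^+$ have bounded exponential moments. A bounded set contains no steep polygon when $M$ is large. Hence $\Xi_M^\pm\to\Xi$ in law. Since $2^{-K}\zeta_M(0)\le\Xi_M^-\le\Xi_M^+$, the required uniform integrability holds.

The final inequality is (2.4), because $2^{-K}\sum_{j<K}W_{s,j}(w)$ has variance at most $R_s(0)$. $\square$

We can now bound the contribution of a whole group, simultaneously for all paths. Write $S_b:=f_{[m_b]}'$, and let $I$ range over the dyadic intervals of length $m_{b+1}$.

LEMMA 2.6. *Let $T/m_{b+1}\ge1$ be a power of two, and let $\lambda(\cdot)$ be a function with values in $[\lambda_0,1/\lambda_0]$. In the truncated case, for $M\ge M_0(K,\eta,\lambda_0)$, there is a random variable $\Gamma_b$ with $E\Gamma_b^2\le C$ such that, for all $1$-Lipschitz $f\in\mathcal F$,*

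$$|Z_b(f)-Z_b(f_{[m_b]})|\le TM^{-1/2}\,\Gamma_b\,e_{m_b}(f)^{1/2}\tag{2.9}$$

*and*

$$\begin{aligned}Z_b(f)\le{}&\sum_I\Big(M^{3/2}\lambda_I\int_I(S_b-S_{b+1})^2+|I|M^{-1/2}\varphi_K\big(s_I,\lambda(s_I)\big)\Big)\\&+TM^{-1/2}\big(C\sqrt K+\Gamma_b\,e_{m_b}(f)^{1/2}\big).\end{aligned}\tag{2.10}$$

*Here $s_I$ is a number within $1/M$ of the value of $S_{b+1}$ on $I$. Also, $\lambda_I=\lambda(s_I)$ if $|S_b-S_{b+1}|\le\eta$ on $I$, and $\lambda_I=\lambda_0$ otherwise.*

*In the white case, for any constant $\lambda>0$, (2.10) holds for all $f\in\mathcal F$, with $\lambda_I=\lambda$ and with $\varphi_K(s,\lambda)$ in the sum.*

PROOF. By scaling we may take $b=0$. Write $N=m_1$. Inequality (2.9) follows from Lemmas 2.3 and 2.4.

Let $q=Q_{N,1}f$, let $s_I$ be the slope of $q$ on $I$, and put

$$f^\sharp:=q+f_{[M]}-f_{[N]}.$$

At the multiples of $M$, $|f^\sharp-f|\le1/2$. Moreover, $e_M(f^\sharp)\le3e_M(f)$. By Lemma 2.3, replacing $f$ by $f^\sharp$ in $Z_0$ produces an error of the form allowed in (2.10).

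On each $I$, $f^\sharp$ is the segment $q|_I$ plus a polygon of mesh $M$ vanishing at both ends. Let $\Xi_I(q)$ be the variable $\Xi_M^+(s_I,\lambda(s_I))$ built around this segment. By its definition,

$$Z_0(f^\sharp)\le\sum_I\Big(M^{3/2}\lambda_I\int_I(S_0-S_1)^2+NM^{-1/2}\,\Xi_I(q)\Big).$$

For fixed $q$, the $\Xi_I(q)$ are one-dependent, and by stationarity Lemma 2.5 applies to each of them. Separate even and odd intervals by the Cauchy–Schwarz inequality, and use that lemma with $\beta=2\sqrt K$. With $\varphi_I:=\varphi_K(s_I,\lambda(s_I))$, this gives

$$E\exp\Big(\sqrt K\sum_I\big(\Xi_I(q)-\varphi_I\big)\Big)\le e^{CKT/N}.$$

Multiply by $e^{-\ell(q)}$ and sum over those $q$ whose slopes lie in $[-2,2]$. We find $U\ge0$, with $P(U>u)\le e^{-u}$, such that for all these $q$,

$$\sum_I\big(\Xi_I(q)-\varphi_I\big)\le K^{-1/2}\big(CKT/N+\ell(q)+U\big).$$

By Lemma 2.2, $\ell(Q_{N,1}f)\le C(T/N)(K+\log e_M(f))$, and (2.10) follows.

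In the white case the covariance depends only on differences of paths. So the variable built around any segment has the law of $\Xi(s,\lambda)$, and the same argument applies with no restriction on the slopes. $\square$

The last lemma identifies the gain per layer.

LEMMA 2.7. *The limit $\kappa$ exists and is finite, positive and continuous. Moreover, uniformly for $|s|\le2$ and for $\lambda$ in compact subsets of $(0,\infty)$,*

$$K^{-1}\varphi_K(s,\lambda)\longrightarrow\kappa(s)\lambda^{-1/3}.\tag{2.11}$$

PROOF. The expectation in (2.1) is nonnegative and superadditive in $T$. Hence the supremum over $T$ is also the limit as $T\to\infty$. By Jensen's inequality, $\psi_K$ is nondecreasing in $K$.

Suppose that the Gaussian process in (2.1) is multiplied by $a$ and the energy by $\lambda$. Changing time by the factor $(\lambda/a)^{2/3}$ shows that the value becomes

$$a^{4/3}\lambda^{-1/3}\psi_K(s).\tag{2.12}$$

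In particular, $\varphi_K(s,\lambda)\le\lambda^{-1/3}\psi_K(s)$.

For a converse, add the white case of (2.10) over $b<B$. Use the orthogonality of the $S_b-S_{b+1}$, inequality (2.5), and $\Gamma e^{1/2}\le K^{1/2}\Gamma^2+K^{-1/2}e$. This gives

$$\sum_{j<BK}W_{s,j}(f)-(\lambda+CK^{-1/2})\int_0^Tf'^2\le T\sum_{b<B}\Big(\varphi_K(s,\lambda)+\sqrt K\,(C+\Gamma_b^2)\Big).$$

Taking expectations and letting $T\to\infty$, then $B\to\infty$, we get

$$(\lambda+CK^{-1/2})^{-1/3}\limsup_k\frac{\psi_k(s)}k-\frac C{\sqrt K}\le\frac{\varphi_K(s,\lambda)}K\le\lambda^{-1/3}\frac{\psi_K(s)}K .\tag{2.13}$$

So the upper limit is finite. Letting $K\to\infty$ shows that it is a limit.

By (2.8), the Sudakov–Fernique inequality and (2.12), for each $\varepsilon>0$ we have $\psi_K(s')\le(1+\varepsilon)\psi_K(s)$ for all $K$, once $|s-s'|$ is small. Thus $\kappa$ is continuous and $\psi_K/K\to\kappa$ locally uniformly. Now (2.11) follows from (2.13).

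It remains to show that $\kappa>0$. Fix a large integer $d$, let $T=2^{dB}$, and start from $f=0$. For $j=dB,d(B-1),\dots,d$ in turn, the current function is linear on each dyadic interval $I$ of length $2^j$. Add to it, or subtract from it, the symmetric tent of height $2^j$ over $I$, whichever gives the larger value of $W_{s,j}(\cdot\,;I)$. This larger value has mean $c2^j$, with $c>0$ independent of $j$ and $d$.

The later steps move the function by at most $2^{j-d+1}$. Given the other layers, the final function on $I$ is one of two deterministic functions, according to the sign chosen. Bounding each of the two increments by its standard deviation, we see that the later steps change the mean of $W_{s,j}(\cdot\,;I)$ by at most $C2^{j-d}$. For large $d$ this is less than $c2^{j-1}$.

The unused layers are independent of the final $f$ and contribute mean zero. By orthogonality, $\int f'^2=4BT$. Hence $\lambda^{-1/3}\psi_{dB+1}(s)\ge B(c/2-4\lambda)$, and we take $\lambda=c/16$. $\square$

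REMARK 2.8. If $R$ is radial and $r=\sqrt{1+s^2}$, then $R_s(y)=r^{-1}R_0(y/r)$. Replacing $f$ by $rf$ in (2.1), and using (2.12) with $a=r^{-1/2}$ and $\lambda=r^2$, gives

$$\kappa(s)=(1+s^2)^{-2/3}\kappa(0).$$

Up to a constant factor, all radial covariances thus have the same limit shape. It is the positive solution $\gamma$ of

$$-\gamma^3\gamma''=(1+s^2)^{-2},\qquad\gamma(-1)=\gamma(1)=0.\tag{2.14}$$

**3. The free field and the branching random walk.** Neither of these fields has the form (1.2). The free field is close enough to such a field for a comparison to preserve the leading constant.

THEOREM 3.1. *Let $\Phi_n$ be the discrete Gaussian free field on $\{0,\dots,n\}^2$, and let $z_n$ be points of this box with $z_n/n\to(a,b)\in(0,1]^2$. There is an absolute constant $c_*\in(0,\infty)$ such that*

$$\frac{L(\Phi_n;z_n)}{n(\log n)^{3/4}}\longrightarrow c_*\,(a+b)\,\gamma\Big(\frac{a-b}{a+b}\Big)$$

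*in $L^1$, and almost surely under any coupling of the $\Phi_n$.*

PROOF. Let $k\ge0$ be smooth, radial, compactly supported and positive definite, with $k(0)=1$. Let $Y$ be Gaussian with covariance

$$R(x)=\frac2\pi\int_1^2k(x/r)\,\frac{dr}r .$$

Theorem 2.1 and Remark 2.8 apply to $Y$. Outside the support radius of $k$, the covariance of the field $X$ in (1.2) is

$$\frac2\pi\int_0^{2^h}k(x/r)\,\frac{dr}r=-\frac2\pi\log|2^{-h}x|+F(2^{-h}x),$$

where $F$ is smooth on $\mathbb R^2$. For bounded $x$ it is $(2/\pi)\log2^h+O(1)$.

Consider first a free field in a box of side of order $n$. Take the paths joining opposite corners of a rectangle whose sides, and whose distance to the boundary of the box, are also of order $n$. The Green function is

$$\Psi(u,v)-\mathfrak a(u-v),\qquad\mathfrak a(x)=\frac2\pi\log|x|+c_0+O(|x|^{-2}).$$

Here $\mathfrak a$ is the potential kernel, and $\Psi(u,v)$ is the mean of $\mathfrak a(\cdot-v)$ under the exit distribution from $u$ ([9], Theorem 4.4.4 and Proposition 4.6.2). The function $\Psi-(2/\pi)\log n$ is harmonic in each variable, and is bounded at distance of order $n$ from the boundary. By the difference estimate for harmonic functions ([9], Theorem 6.3.8), used once in each variable, its mixed second differences are $O(n^{-2})$ on the rectangle.

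The change of coordinates $v\mapsto(t,y)$ is a similarity. So on the rectangle, the covariances of the free field and of $X$ differ by a kernel with mixed second differences $O(n^{-2})$, plus an error $O((1+|u-v|)^{-2})$. For two paths $\pi,\tilde\pi$, the variances of the difference of their weights in the two fields therefore differ by at most

$$Cn+\frac C{n^2}\Big(\sum_t|\pi(t)-\tilde\pi(t)|\Big)^2\le Cn+\frac Cn\sum_t\big(\pi(t)-\tilde\pi(t)\big)^2 .$$

For $\pi\ne\tilde\pi$, this is bounded by the variance of the increment of the process

$$\pi\mapsto C\sqrt n\,\xi_\pi+Cn^{-1/2}\sum_t\xi_t\,\pi(t),$$

where all the $\xi$ are independent standard normal variables. The expected maximum of this process is $O(n)$. For the first term this holds because there are at most $e^{Cn}$ paths, and for the second it follows from summation by parts. By the Sudakov–Fernique inequality, used in both directions, the expected passage times in the two fields differ by $O(n)$. The asserted asymptotics thus holds for the mean passage time across such an interior rectangle, with

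$$c_*=\big(128\,\kappa(0)^3/27\big)^{1/4}(\log2)^{-3/4}.$$

We now return to $\Phi_n$. On $\{0,\dots,n\}^2$, the free field of $\{-n,\dots,2n\}^2$ is $\Phi_n$ plus an independent centered field. Jensen's inequality therefore gives the upper bound for $EL(\Phi_n;z_n)$. For the lower bound, follow a fixed path from $0$ to $\lfloor\delta z_n\rfloor$, an optimal one from there to $\lfloor(1-\delta)z_n\rfloor$, and a fixed one to $z_n$. The fixed parts have mean zero, and we let $\delta\to0$.

Finally, the Green function is at most $C\log(Cn/(1+|u-v|))$, so the weight of each path has variance $O(n^2)$. By (2.4), $E|L-EL|=O(n)$ and

$$P\big(|L-EL|>\varepsilon n(\log n)^{3/4}\big)\le2\exp\big(-c\varepsilon^2(\log n)^{3/2}\big).\tag{3.1}$$

The right-hand side is summable in $n$. $\square$

The layers of the branching random walk jump across the lines of the grid, and a path may run along these lines. For the upper bound we therefore expand a different function, which records where the path enters each row.

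THEOREM 3.2. *Let $L$ be the passage time from $(0,0)$ to $(n-1,n-1)$ in the branching random walk. There are constants $0<c<C$ such that, for all large $n=2^h$,*

$$cn(\log n)^{3/4}\le EL\le Cn(\log n)^{3/4}.$$

*Moreover, (3.1) holds.*

PROOF. The weight of each path has variance $O(n^2)$, which gives (3.1), as already observed in [8].

*Upper bound.* The last vertex has mean zero. By symmetry, it is enough to bound the weight of the vertices which are followed by a horizontal step. Let $\theta(u)$ be the abscissa at which the path enters row $u$, with $\theta(0)=0$ and $\theta(n)=n-1$, and interpolate linearly. Let $\xi_j(x,u)$ be the variable of the square of side $2^j$ containing $(x,u)$, these variables being extended to the whole plane. For a dyadic interval $J\subset[0,n)$, set

$$A_J(\theta):=\sum_{j:\,2^j<|J|}\ \sum_{u\in2^j\mathbb Z\cap J}\int_{\theta(u)}^{\theta(u+2^j)}\xi_j(x,u)\,dx .$$

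The weight in question is $A_{[0,n)}(\theta)$, plus a centered term which does not depend on the path. We claim that, for $\Lambda\ge1$ and prescribed end values on $J$,

$$E\sup_{0\le\theta'\le\Lambda}|A_J(\theta)|\le C\Lambda^{3/4}|J|h^{3/4}.\tag{3.2}$$

Let $M\in[\sqrt h,2\sqrt h)$ be a power of two. Consider layer $j$, shrink both axes by $2^j$, and suppose first that $T:=2^{-j}|J|\ge M$. The layer contributes $2^j\mathcal A(\theta)$, where

$$\mathcal A(\theta)=\sum_{u=0}^{T-1}\int_{\theta(u)}^{\theta(u+1)}\xi(x,u)\,dx$$

and $\xi$ is constant on unit squares. If $\theta$ and $\tilde\theta$ are polygons of unit mesh and $\delta_u=|\theta(u)-\tilde\theta(u)|$, then

$$\operatorname{var}\big(\mathcal A(\theta)-\mathcal A(\tilde\theta)\big)\le4\sum_u\min(\delta_u,\delta_u^2)\le4\sum_u\delta_u^{3/2}\le CT\|\theta-\tilde\theta\|^{3/2}.$$

Let $\Pi$ be the orthogonal projection of $L^2[0,T]$ onto the polygons of unit mesh. By the last display, $Z(f):=\Lambda^{-3/4}\mathcal A(\Lambda\Pi f)$ satisfies (2.6).

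Write $\theta=\Lambda f$, with $f$ $1$-Lipschitz. Then $\mathcal A(\theta)=\Lambda^{3/4}Z(f_{[1]})$, and Lemma 2.3 compares $Z(f_{[1]})$ with $Z(q)$, where $q=Q_{M,1}f$. The polygon $q$ is $2$-Lipschitz, so $\operatorname{var}Z(q)\le2T$. A union bound gives $|Z(q)|\le C\sqrt{T(\ell(q)+U)}$ for all such $q$, with $P(U>u)\le2e^{-u}$. Use Lemma 2.2 and return to the original scale. The contribution of layer $j$ is then at most

$$\Lambda^{3/4}|J|M^{-1/2}\,\Gamma_j\,e_{2^jM}(f)^{1/2},\qquad E\Gamma_j^2\le C .$$

By the Cauchy–Schwarz inequality and (2.5), the supremum of the sum over these $j$ has mean at most $C\Lambda^{3/4}|J|M^{-1/2}h$. There are at most $\log_2M$ layers with $T<M$. For each of them, the same argument with $M$ replaced by $1$ gives the bound $C\Lambda^{3/4}|J|$. This proves (3.2).

The variables in (3.2) have variance at most $\Lambda|J|^2$. Apply (2.4) and a union bound over $J$, over integer end values in $[0,n]$, and over the powers of two $\Lambda\le4n$. There are polynomially many choices, so the cost is of order $\Lambda^{1/2}|J|\sqrt h$. Thus all these suprema are simultaneously at most

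$$\Gamma\Lambda^{3/4}|J|h^{3/4},\qquad\text{with }E\Gamma\le C .$$

To remove the bound on $\theta'$, we use a Calderón–Zygmund decomposition. For $r\ge0$, let $\mathcal J_r$ consist of the maximal dyadic intervals on which the mean slope of $\theta$ exceeds $2^r$. They have integer endpoints and total length at most $2^{-r}n$. Let $\theta_r$ be $\theta$ made linear on each of them. Then $0\le\theta_r'\le2^{r+1}$ and $\theta_h=\theta$.

The functions $\theta_r$ and $\theta_{r+1}$ agree outside the interiors of the intervals of $\mathcal J_r$. A dyadic interval with an endpoint in the interior of $J\in\mathcal J_r$ is strictly contained in $J$. Hence

$$A_{[0,n)}(\theta_{r+1})-A_{[0,n)}(\theta_r)=\sum_{J\in\mathcal J_r}\big(A_J(\theta_{r+1})-A_J(\theta_r)\big).$$

It follows that $|A_{[0,n)}(\theta)|\le C\Gamma nh^{3/4}\sum_{r\ge0}2^{-r/4}$, which is the upper bound.

*Lower bound.* We adapt the construction at the end of the proof of Lemma 2.7. Work in the coordinates $(t,y)$, with $T=2n-2$. The weight of a curve is the sum of the field at its integer times. Let $M\in[32\sqrt h,64\sqrt h)$ be a power of two.

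Start from $f=0$, and go downward through the multiples $j$ of $d$ with $d\le j\le h-\log_2M$. At step $j$, use the dyadic subintervals of $[0,T]$ of length $m=2^{j-h}MT$, and tents of height $2^{j+2}$. Add a tent, with the sign favored by layer $j$, only on those intervals where the current slope is at most $1/2$ in absolute value.

Each step changes the slope by at most $8/M$. So all slopes stay in $[-3/4,3/4]$, and by orthogonality their mean square is at most $64h/M^2\le1/16$. At least half of the intervals are therefore used at each step.

On the middle half of a used interval, the two candidates are at least $2^{j+2}$ apart. The squares of side $2^j$ visited there by one of them are never visited by the other. There are at most $Cm2^{-j}$ such squares, so the difference of the two weights has variance at least $cm2^j$. The better candidate thus has mean weight at least $c\sqrt{m2^j}$ in layer $j$.

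At the end, round the curve to the lattice path $\pi(t)=2\lfloor(t+f(t))/2\rfloor-t$. This path is within $C2^{j-d}$ of the curve obtained at step $j$. Both lattice coordinates of that curve increase at speed at least $1/8$. So, in an interval of length $m$, the path and the curve lie in different squares of side $2^j$ at no more than $C2^{-d}m$ times. For each of the two signs, and given the other layers, the resulting change of weight has variance at most $C2^{-d}m2^j$.

For $d$ large, half of the gain therefore survives. Unused intervals and unused layers contribute mean zero. Each of the layers used, whose number is of order $h$, contributes at least $cnM^{-1/2}$. Hence $EL\ge cnh^{3/4}$. $\square$

**4. Concluding remarks.** By (2.2), the limit shape has strictly negative second derivative in every interior direction. The proof in the Appendix also shows that it is comparable to $\sqrt{1-s^2}$.

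The equation can be read as follows. As the resolution is refined, the slope of a path at a uniformly chosen time is a martingale in $[-1,1]$. By (2.11), each layer yields a gain $\kappa(s)\lambda^{-1/3}$ when the variance of that martingale has price $\lambda$. If $V(u,s)$ is the value of $u$ remaining layers at slope $s$, the price is $-V_{ss}/2$. This leads to

$$V_u=\kappa(s)\,(-V_{ss}/2)^{-1/3},$$

and $V=u^{3/4}g(s)$ is a solution precisely when $g$ satisfies the differential equation in (2.2). The Appendix turns this reading into a proof.

Some questions remain open. We have not proved that $L/(nh^{3/4})$ converges for the branching random walk, whose layers are neither stationary nor continuous. The condition $p>10$ comes from Lemma 2.4 and is not claimed to be optimal. We do not know the value of $c_*$.

## APPENDIX

The moment condition is used only in the reduction to bounded layers. We rely on the following result of Martin ([11]; see also [12], Proposition 3.4). For i.i.d. weights $\omega\ge0$ on $\mathbb Z^2$, the largest weight of a connected set of $k$ sites containing the origin has mean at most

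$$Ck\int_0^\infty P(\omega>x)^{1/2}\,dx.\tag{A.1}$$

The bound extends to stationary weights of finite range. Indeed, split the sites into residue classes modulo a large integer $r$, and apply (A.1) to each class on the lattice of $r\times r$ blocks.

From now on, $T=n$, and $f$ ranges over the $1$-Lipschitz functions with $f(0)=0$ and $f(n)=y_n$. Choose $M\in[\sqrt h,2\sqrt h)$ such that $n/M$ is a power of two. For fixed $K$, let $B$ be the largest integer with $m_B\le n$. Then $0\le h-BK=O(\log h)$.

LEMMA A.1. *There is a truncation of $Y$ such that, for each $K$,*

$$E\Big|L_n-\sup_f\sum_{b<B}Z_b(f)\Big|=o(nh^{3/4}).$$

PROOF. Let $\nu_r(x)$ be the sum of the supremum norm and the Lipschitz constant of $Y$ on the open disc of center $x$ and radius $r$. It has $p$ moments. Choose $\alpha$ with $1/(p-2)<\alpha<1/8$, and put

$$\chi(x):=\min\big(1,\operatorname{dist}(x,\{\nu_2>M^\alpha\})\big),\qquad Y^M:=\chi Y-E(\chi Y).$$

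These fields are centered and stationary, with a common finite range. Their supremum norms and Lipschitz constants are at most $2M^\alpha$. Their increments over $|x-x'|\le1$ are at most $\nu_2(x)|x-x'|$, and $Y^M(0)\to Y(0)$ in $L^3$. So (i)–(iii) hold.

On the unit square with corner $z\in\mathbb Z^2$,

$$|Y-\chi Y|\le\nu_5(z)\mathbf 1_{\{\nu_5(z)>M^\alpha\}}.$$

The graph of $f$ meets a connected family of $O(n2^{-j})$ squares of side $2^j$. By (A.1), replacing $Y_j$ by $Y_j^M$ changes the integral along $f$ by an amount whose supremum has mean at most

$$CnM^{\alpha(1-p/2)}=o(nM^{-1/2}).$$

The sum over the $h$ layers is $o(nh^{3/4})$. Applied to $\nu_5$ itself, (A.1) shows that any one layer contributes $O(n)$. So the layers $j\ge BK$ may be dropped.

Finally, each lattice path is $1$-Lipschitz, and each $f$ is within $2$ of a lattice path. Passing between the integral along $f$ and the sum along that path costs $O(n2^{-j}+1)$ in layer $j$, in the same sense and again by (A.1). The total cost is $O(n)$. $\square$

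PROOF OF THEOREM 2.1. The claims about $\kappa$ are in Lemma 2.7. After solving (2.2), we use a supersolution to make the inequalities (2.10) telescope. We then use a subsolution to build a good path, from the coarse scales to the fine ones. Limits are taken first in $n$, then in $K$, and last in $\varepsilon$.

*The equation.* The function $g_0=\sqrt{1-s^2}$ satisfies $-g_0^3g_0''=1$. A small multiple of $g_0$ is therefore a subsolution of (2.2), and a large multiple is a supersolution. The method of sub- and supersolutions gives a solution between them on every compact subinterval of $(-1,1)$. The Arzelà–Ascoli theorem then gives one on the whole interval. The difference of two positive solutions would have positive second derivative at a positive maximum, so the solution is unique. We shall use the equation in the form

$$\tfrac34g=\kappa\,(-g''/2)^{-1/3}.\tag{A.2}$$

Fix $\varepsilon>0$, and put $u_b:=\varepsilon h+bK$ for $0\le b\le B$. Uniformly in $b$,

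$$u_{b+1}^{3/4}-u_b^{3/4}=\big(\tfrac34+o(1)\big)Ku_b^{-1/4}\qquad\text{as }n\to\infty .\tag{A.3}$$

*Upper bound.* Let $G(x):=(1+\varepsilon)g((1-\delta)x)$, where $0<\delta<\varepsilon$. On $[-1-\delta,1+\delta]$ this function is positive and of class $C^2$, with $G''<0$. If $\delta$ is small, (A.2) and the continuity of $\kappa$ give, on that interval,

$$\tfrac34G\ge(1+\varepsilon)\,\kappa\,(-G''/2)^{-1/3}.\tag{A.4}$$

Set

$$V_b:=u_b^{3/4}G,\qquad\lambda^{(b)}:=(1+\varepsilon)^{-1}M^{-3/2}(-V_b''/2).$$

Since $u_b$ and $M^2$ are both of order $h$, the $\lambda^{(b)}$ take their values in an interval $[\lambda_0,1/\lambda_0]$ which does not depend on $K$ or $n$. Choose $\eta$ so that $G''$ varies by a factor at most $1+\varepsilon$ over distances up to $2\eta$. Apply Lemma 2.6 to group $b$, with the function $\lambda^{(b)}$.

On each interval $I$, $S_{b+1}$ is constant and is the mean of $S_b$. The first-order term in Taylor's formula therefore integrates to zero. For both possible values of $\lambda_I$ we obtain

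$$M^{3/2}\lambda_I\int_I(S_b-S_{b+1})^2\le\int_I\big(V_b(S_{b+1})-V_b(S_b)\big).$$

Next, by (2.11) and (A.4),

$$M^{-1/2}\varphi_K\big(s_I,\lambda^{(b)}(s_I)\big)\le\big((1+\varepsilon)^{-2/3}+o(1)\big)\tfrac34Ku_b^{-1/4}G(s_I),$$

where the $o(1)$ tends to zero as $K\to\infty$, uniformly in $n$, $b$ and $s_I$. For $K$ large, and then $n$ large, (A.3) shows that the right-hand side is at most the value on $I$ of $V_{b+1}(S_{b+1})-V_b(S_{b+1})$. So (2.10) becomes

$$Z_b(f)\le\int_0^n\big(V_{b+1}(S_{b+1})-V_b(S_b)\big)+nM^{-1/2}\big(C\sqrt K+\Gamma_b\,e_{m_b}(f)^{1/2}\big).$$

By (2.5), for all $f$,

$$nM^{-1/2}\sum_{b<B}\big(C\sqrt K+\Gamma_b\,e_{m_b}(f)^{1/2}\big)\le\mathcal R,$$

where

$$\mathcal R:=CnM^{-1/2}\Big(B\sqrt K+\Big(h\sum_{b<B}\Gamma_b^2\Big)^{1/2}\Big),\qquad E\mathcal R\le CK^{-1/2}nh^{3/4}.\tag{A.5}$$

Now sum over $b$. Since $V_0\ge0$ and $V_B$ is concave,

$$\sup_f\sum_{b<B}Z_b(f)\le nV_B(y_n/n)+\mathcal R .$$

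With Lemma A.1, and taking the limits in the stated order, this proves

$$E\Big(\frac{L_n}{nh^{3/4}}-g(s)\Big)_+\longrightarrow0.\tag{A.6}$$

*Lower bound.* Take $\varepsilon<g(s)$, and now let

$$G:=\frac{g-\varepsilon}{1+\varepsilon},\qquad V_b:=u_b^{3/4}G,\qquad\lambda^{(b)}:=(1+\varepsilon)M^{-3/2}(-V_b''/2).$$

By (A.2),

$$\tfrac34G\le(1+\varepsilon)^{-4/3}\kappa\,(-G''/2)^{-1/3}.\tag{A.7}$$

Choose $\eta$ so that the closed $\eta$-neighborhood of $\{g\ge\varepsilon\}$ lies in $(-1,1)$. We also require that, on this neighborhood, $G''$ varies by a factor at most $1+\varepsilon$ over distances up to $\eta$.

Let $f_B$ be linear. For $b=B-1,\dots,0$, obtain $f_b$ from $f_{b+1}$ as follows. On a dyadic interval $I$ of length $m_{b+1}$, the function $f_{b+1}$ has a constant slope $x$. If $g(x)\le\varepsilon$, leave it unchanged there. Otherwise, form the variable $\Xi_M^-(x,\lambda^{(b)}(x))$ of group $b$ around this segment. Then add, suitably rescaled, a polygon with rational nodal values which attains that supremum within $1/M$. The slopes change by at most $\eta$, so all the $f_b$ are $1$-Lipschitz.

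Group $b$ is independent of $f_{b+1}$. Write $Z_{b,I}$ for the part of $Z_b$ over $I$. On a modified interval, Taylor's formula gives

$$\begin{aligned}E\Big(Z_{b,I}(f_b)+\int_IV_b(f_b')\ \Big|\ f_{b+1}\Big)&\ge|I|V_b(x)+|I|M^{-1/2}\Big(E\,\Xi_M^-\big(x,\lambda^{(b)}(x)\big)-\frac1M\Big)\\&\ge|I|V_{b+1}(x).\end{aligned}$$

The second inequality holds for $K$ large and then $n$ large, by Lemma 2.5, (2.11), (A.7) and (A.3). On an unmodified interval the conditional expectation equals $|I|V_b(x)$. This is again at least $|I|V_{b+1}(x)$, because $G(x)\le0$. Summing over $I$ and $b$,

$$\sum_{b<B}EZ_b(f_b)\ge nV_B(y_n/n)-n(\varepsilon h)^{3/4}\max g .$$

The final path $f=f_0$ satisfies $f_{[m_b]}=f_b$. By (2.9) and (A.5), replacing each $Z_b(f_b)$ by $Z_b(f)$ costs at most $CK^{-1/2}nh^{3/4}$ in mean. Lemma A.1 now gives

$$\liminf_{n\to\infty}\frac{EL_n}{nh^{3/4}}\ge g(s).$$

Together with (A.6), and since $h\sim\log_2n$, this proves (2.3). $\square$
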